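\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[utf8]{inputenc}

\title[Density of nonuniform hyperbolicity for analytic cocycles]
{Density of nonuniform hyperbolicity for analytic pseudo-unitary and symplectic cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defini}[theorem]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\Uu}{{\mathcal U}}
\newcommand{\Vv}{{\mathcal V}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\MM}{{\mathbb M}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
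\newcommand{\VV}{{\mathbb V}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\XX}{{\mathbb X}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\one}{{\bf 1}}
\newcommand{\nul}{{\bf 0}}
\newcommand{\ee}{{\bf e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\HSp}{{\rm HSp}}
\newcommand{\Un}{{\rm U}}
\newcommand{\pmat}[1]{\begin{pmatrix} #1 \end{pmatrix}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\begin{abstract}
Over an ergodic homeomorphism of a compact analytic manifold, the real-analytic symplectic and hermitian-symplectic cocycles having no zero Lyapunov exponent are shown to be dense, provided the support of the measure has positive logarithmic capacity. Nothing else is assumed about the dynamics. The same holds for Schr\"odinger operators on strips, where only the diagonal potential is perturbed, and for $\Un(c,d)$, apart from the $c-d$ exponents that the signature forces to vanish. If the base map is Lipschitz, density in the H\"older and smooth classes holds for every non-atomic ergodic measure. The theorems of Avila and Xu give one positive exponent; here all $d$ are obtained.
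\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic question about linear cocycles is whether zero Lyapunov exponents can be removed by a small perturbation. For $\SL(2,\RR)$, the Herman-Avila-Bochi formula \cite{Her,AB} produces positive exponents along a circle of cocycles. Avila \cite{Av} found a local version of the formula and deduced that positive exponents are dense over every non-periodic base, in all usual regularity classes including the analytic one. Sadel \cite{Sa} extended the Herman-Avila-Bochi formula to pseudo-unitary and hermitian-symplectic cocycles, and Xu \cite{Xu} extended Avila's theorem to $\Sp(2d,\RR)$, $\HSp(2d)$ and $\Un(d,d)$.

In higher dimension these formulas control the \emph{sum} of the first $d$ exponents. Accordingly, Xu's theorem gives density of cocycles with \emph{at least one} positive exponent. Nonuniform hyperbolicity, and localization on a strip, require the \emph{smallest} of the $d$ exponents to be positive. As Xu points out \cite[Section~1.3]{Xu}, the obstacle is that Kotani theory \cite{Ko,KS} yields no determinism when only some of the exponents vanish. The full spectrum has been treated over special bases, for instance for independent matrices \cite{GM}, for fiber-bunched cocycles over hyperbolic systems \cite{BV}, and for analytic one-frequency $\Sp(4,\RR)$ cocycles with vanishing accelerations \cite{WXZ}.

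This paper shows that positivity of the smallest exponent is dense over general bases, in the analytic category. The main step is a form of determinism with exponential accuracy (Proposition~\ref{prop-det}). It needs only that one of the $d$ exponents vanishes on an interval of parameters, and the remaining directions need not be dominated. It is confronted with analytic perturbations that vanish on a long piece of orbit and are not too small at the next point.

\subsection{Pseudo-unitary cocycles}

For $c\geq d\geq1$ put
\[
\Gg=\pmat{\one_c&\nul\\ \nul&-\one_d},\qquad \Un(c,d)=\{\Tt:\Tt^*\Gg\Tt=\Gg\}.
\]
Let $\XX$ be a compact real-analytic manifold, analytically embedded in a Euclidean space. Let $f$ be a homeomorphism of $\XX$ and $\mu$ an ergodic invariant probability measure. A continuous map $\Aa$ from $\XX$ to the invertible matrices has iterates $\Aa_n(x)=\Aa(f^{n-1}x)\cdots\Aa(x)$ and $\Aa_{-n}(x)=\Aa_n(f^{-n}x)^{-1}$. Its Lyapunov exponents and their sums are
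\[
L_j=\lim_{n\to\infty}\frac1n\int\ln\sigma_j(\Aa_n)\,d\mu,\qquad L^j=L_1+\dots+L_j,\qquad L^0=0,
\]
where $\sigma_1\geq\sigma_2\geq\dots$ are the singular values. For a $\Un(c,d)$-cocycle the exponents are $\pm L_1,\dots,\pm L_d$ together with $c-d$ zeros. Thus $L_d>0$ means that there are as few zero exponents as the group permits.

Let $C^\omega_h(\XX)$ be the Banach algebra of real functions with a bounded holomorphic extension to the $h$-neighborhood of $\XX$ in its complexification. For a torus this is the usual strip of width $h$. The union $C^\omega(\XX)$ of these algebras carries the inductive limit topology, so each neighborhood of $0$ contains a ball of each $C^\omega_h(\XX)$. Spaces of maps into a matrix group are defined through the real and imaginary parts of the entries.

The only condition needed for the analytic case is the following:
\begin{equation}\label{eq-LP}
\int|\ln\dist(x,y)|\,d\mu(x)<\infty\quad\text{for at least one } y\in\supp\mu .
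\end{equation}
It holds whenever $\supp\mu$ has positive logarithmic capacity, in particular if it has positive Hausdorff dimension. Indeed, the support then carries a probability measure with bounded logarithmic potential, and Fubini's theorem provides $y$.

\begin{theorem}\label{th-an}
Let $\GG=\Un(c,d)$.
\begin{enumerate}[{\rm (i)}]
\item If \eqref{eq-LP} holds, then the cocycles with $L_d>0$ are dense in $C^\omega(\XX,\GG)$.
\item If $\dim\XX\geq2$ and $\supp\mu$ has positive volume, then they are dense in $C^\omega_h(\XX,\GG)$ for each fixed $h$.
\end{enumerate}
\end{theorem}

Part (ii) applies to every ergodic volume-preserving map in dimension at least two, such as skew-shifts and minimal translations with arbitrary frequencies. For smooth cocycles, \eqref{eq-LP} can be dropped.

\begin{theorem}\label{th-sm}
Let $\GG=\Un(c,d)$. If $f$ is Lipschitz and $\mu$ has no atoms, then the cocycles with $L_d>0$ are dense in $C^p(\XX,\GG)$ for every $p\in[0,\infty]$.
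\end{theorem}

\begin{rem}
Atoms have to be excluded, since over a periodic orbit there are open sets of elliptic cocycles. The analytic case is not settled here for non-atomic measures whose logarithmic potential is infinite at every point of the support. No claim is made that the positive exponents are distinct.
\end{rem}

\subsection{Symplectic cocycles and operators on strips}

The Cayley matrix
\[
\Cc=\frac1{\sqrt2}\pmat{\one_d&-i\one_d\\ \one_d&i\one_d}
\]
conjugates the hermitian-symplectic group $\HSp(2d)$ to $\Un(d,d)$, and $\Sp(2d,\RR)$ to $\Un(d,d)\cap\Sp(2d,\CC)$. For these groups $L_d>0$ says that no exponent vanishes.

\begin{theorem}\label{th-sp}
Theorems~\ref{th-an} and \ref{th-sm} also hold for $\GG=\HSp(2d)$ and $\GG=\Sp(2d,\RR)$.
\end{theorem}

Over a Diophantine translation of a torus all exponents are continuous on $C_h^\omega$ \cite{DK}. This gives the following, in every homotopy class.

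\begin{coro}
Let $f$ be a Diophantine translation of $\TT^\nu$, $\nu\geq2$, and let $\GG$ be one of the groups above. Then $L_d>0$ on an open and dense subset of $C^\omega_h(\TT^\nu,\GG)$.
\end{coro}

Next let $V$ be a continuous map from $\XX$ to the real symmetric $d\times d$ matrices, and consider
\[
(H_x\psi)_n=\psi_{n+1}+\psi_{n-1}+V(f^nx)\psi_n\qquad\text{on }\ell^2(\ZZ)\otimes\CC^d .
\]
For a strip in a lattice, the off-diagonal part of $V$ is the adjacency matrix of the cross section, so only the diagonal may be changed.

\begin{theorem}\label{th-strip}
Let $\Bb$ be $C^\omega(\XX)$, $C^\omega_h(\XX)$ or $C^\infty(\XX)$, and assume the hypotheses on the base from Theorem~\ref{th-an}{\rm(i)}, \ref{th-an}{\rm(ii)} or \ref{th-sm}, respectively. In the last case let $V$ be H\"older. Then for each $E\in\RR$, every neighborhood of $0$ in $\Bb^d$ contains some $b$ such that the operator with potential $V-\diag b$ has no zero Lyapunov exponent at the energy $E$.
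\end{theorem}

All these results are derived from one criterion, Theorem~\ref{th-crit}.

\section{Structure of the invariant subspaces}

Write $\langle v,w\rangle=v^*\Gg w$, $q(v)=\langle v,v\rangle$ and $Y^\dagger=\Gg Y^*\Gg$. The words positive, negative, isotropic and orthogonal refer to this form. Norms and orthonormal bases are Euclidean.

We use two kinds of families $\Tt(x,w)$, $w\in\CC^N$, each with a distinguished direction $\ee\in\RR^N$.

\smallskip
\noindent{\bf (A)} Let $\Aa$ be continuous with values in $\Un(c,d)$ or in $\Un(d,d)\cap\Sp(2d,\CC)$. Let $\MM$ be the space of complex $d\times c$ matrices, respectively of complex symmetric $d\times d$ matrices. Choose a basis $E_1,E_2,\dots$ of $\MM$ consisting of real matrices, and put
\[
\Tt(x,w)=e^{iw_0\Gg}\exp\Big(\sum_{\alpha\geq1}w_\alpha Q_\alpha\Big)\Aa(x),\qquad
Q_\alpha=\pmat{\nul&E_\alpha^\top\\E_\alpha&\nul}.
\]
Here $\ee$ is the direction of $w_0$. For real $w$ the matrix stays in the given group.

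\smallskip
\noindent{\bf (B)} With $c=d=N$ and $\ee=(1,\dots,1)$, put
\[
\Tt(x,w)=\Cc\pmat{E-V(x)+\diag(w_1,\dots,w_d)&-\one\\ \one&\nul}\Cc^* .
\]

In both cases $\ee_\alpha$, $\alpha\geq1$, denotes the direction of $w_\alpha$. Throughout, $b\in C(\XX,\RR^N)$ satisfies $\sup|b|<\delta$, where $\delta\leq1$ is a constant fixed in Lemma~\ref{lem-sens}. The iterates of the cocycle $x\mapsto\Tt(x,b(x)+z\ee)$ are denoted by $\Tt_n(x,z)$ and its exponents by $L_j(z)$. We have
\begin{equation}\label{eq-sym}
\Tt_n(x,\bar z)^\dagger=\Tt_n(x,z)^{-1}.
\end{equation}
For $\im z\geq0$, with $\kappa>0$ uniform for bounded $z$,
\begin{equation}\label{eq-mon}
q(\Tt_1v)\leq q(v),\qquad q(\Tt_2v)\leq q(v)-\kappa\,(\im z)\,|v|^2 .
\end{equation}
In case (A) this is clear from the form of $e^{iz\Gg}$. In case (B) one step lowers $q(\Cc(\psi_0,\psi_{-1}))$ by $2\im z\,|\psi_0|^2$.

By the usual cone criterion, \eqref{eq-mon} makes the cocycle uniformly hyperbolic for $\im z>0$, with constants uniform in $b$ and locally uniform in $z$. The stable space $\WW_+(x,z)$ is positive definite of dimension $c$. The unstable space $\WW_-(x,z)$ is negative definite of dimension $d$. Both are continuous in $x$ and holomorphic in $z$, cf.\ \cite{Sa}. They are graphs of contractions $\varrho_+:\CC^c\to\CC^d$ and $\varrho_-:\CC^d\to\CC^c$.

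By \eqref{eq-sym} the cocycle is also uniformly hyperbolic for $\im z<0$. For all non-real $z$ let $P_+$ and $P_-=\one-P_+$ be the stable and unstable projections. Then
\begin{equation}\label{eq-P-sym}
P_\pm(x,\bar z)=P_\mp(x,z)^\dagger .
\end{equation}
The Green function along the orbit of $x$ is
\[
G_{jl}=\begin{cases}
\Tt_{j-l}(f^lx)P_+(f^lx),& j>l,\\
P_+(f^lx)-\frac12,& j=l,\\
-\Tt_{j-l}(f^lx)P_-(f^lx),& j<l.
\end{cases}
\]
It satisfies $G_{jl}(\bar z)=-G_{lj}(z)^\dagger$. At a real argument $t$, the symbols $\WW_\pm$, $\varrho_\pm$, $P_\pm$ and $G_{jl}$ mean nontangential limits from above.

\begin{lemma}\label{lem-green}
Every finite principal block of $(i\Gg G_{jl})_{j,l}$ has nonnegative imaginary part for $\im z>0$. Its boundary values exist almost everywhere, and
\[
\int_{-1}^1\|G_{jl}(t)\|^{1/2}\,dt\leq C
\]
uniformly in $x,b,j,l$.
\end{lemma}

\begin{proof}
For finitely supported $(g_l)$ put $\psi_j=\sum_lG_{jl}g_l$. The cocycle maps $\psi_j+g_j/2$ to $\psi_{j+1}-g_{j+1}/2$. Summing the first inequality of \eqref{eq-mon} over $j$ gives $\re\sum_j\langle g_j,\psi_j\rangle\geq0$, which is the first claim. A scalar Herglotz function $m$ obeys Kolmogorov's bound $\int_{-1}^1|m|^{1/2}dt\leq C|m(i)|^{1/2}$. Since $G_{jl}(i)$ is uniformly bounded, polarization gives the rest.
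\end{proof}

For real $t$ let $k(t)\leq d$ be the number of positive exponents. Let $E^s\oplus E^c\oplus E^u$ be the Oseledets splitting according to the sign of the exponent. The spaces $E^s,E^u$ are isotropic of dimension $k(t)$, and $E^c=(E^s\oplus E^u)^\perp$ has signature $(c-k(t),d-k(t))$.

We need the following version of Kotani's reflectionless property. For $k(t)=0$ and $c=d$ it is due to \cite{KS,Xu}, and for a dominated two-dimensional center see \cite{GJY}. Since no domination is available here, a proof is included. Its first step follows \cite{DS,KS}, and its second adapts an idea of Breimesser and Pearson \cite{BP}.

\begin{theorem}\label{th-kot}
For almost every $(x,t)\in\XX\times\RR$ one has
$\rank\big(P_+-P_+^\dagger\big)(x,t)=2k(t)$.
\end{theorem}

\begin{proof}
Fix $k$ and consider only those $t$ with $k(t)=k$. Put $m=c-k$.

\emph{Step 1: $\WW_+\cap E^c$ is positive definite of dimension $m$.}
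We first show that $q|_{\WW_+}$ has rank at least $m$, for which we may assume $m\geq1$. The functions $L^j(z)$ and $L^+=\max_jL^j$ are subharmonic and locally bounded on $\CC$. The function
\[
v=2L^+-L^k-L^{d+m}
\]
is nonnegative and vanishes at $t$. Project the Riesz measure of $L^+$ to the real axis and differentiate. This shows that, for almost every $t$, the disc of radius $\rho$ about $t$ has Riesz mass $O(\rho)$. The mean of $L^+$ over that disc is then $L^+(t)+O(\rho)$. By the sub-mean inequality for $L^k$ and $L^{d+m}$, the mean of $v$ is $O(\rho)$. Hence there are $z_j\to t$, nontangentially from above, with $v(z_j)\leq C\im z_j$.

For $\im z>0$ let $g(x,z)>0$ be the $m$-th largest eigenvalue of $q|_{\WW_+}$ relative to the Euclidean norm. Equip $\WW_+$ with the inner product $q$. By \eqref{eq-mon}, $\Tt_2|_{\WW_+}$ is a contraction whose $m$-th singular value is at most $(1-\kappa\im z/g)^{1/2}$. The $m$ largest exponents on $\WW_+$ are $L_{d+1},\dots,L_{d+m}$. Subadditivity gives
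\[
\frac{\kappa\im z}{4}\int\frac{d\mu}{g(x,z)}\leq L^d(z)-L^{d+m}(z)\leq v(z).
\]
By Fatou's lemma along $z_j$, we get $g(x,t)>0$ almost everywhere.

The invariant bundle $\WW_+(\cdot,t)$ is the sum of its intersections with $E^s,E^c,E^u$. As $q\geq0$ on it, the two isotropic summands lie in the kernel of $q|_{\WW_+}$. So $\WW_+\cap E^c$ is a nonnegative subspace of $E^c$ on which $q$ has rank at least $m$. This proves Step~1.

Let $\WW_0$ be the orthogonal complement of $\WW_+\cap E^c$ in $E^c$. It is invariant and negative definite of dimension $d-k$.

\emph{Step 2: $\WW_-=E^u\oplus\WW_0$.}
The right side is the graph of a contraction $\tilde\varrho(x,t)$. The maximal negative definite subspaces of $E^c$ form a symmetric space, and the cocycle acts isometrically on these spaces. Let $\omega_\eps(x,t)$ be the supremum of the distances between $\tilde\varrho$ and the contractions with graphs $E^u\oplus\WW'$, over all $\WW'$ within invariant distance $\eps$ of $\WW_0$. Then $\omega_\eps$ is bounded and tends to $0$ pointwise as $\eps\to0$.

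Fix a negative definite $d$-dimensional subspace $\VV\subset\CC^{c+d}$. Since $\VV^\perp\cap E^s=0$, the space $\VV\cap(E^s\oplus E^c)$ has dimension $d-k$. Its projection $\hat\VV(x,t)$ to $E^c$ is negative definite. We can write $\VV=(\one+Y)(E^u\oplus\hat\VV)$, where
\[
YE^u\subset E^c\oplus E^s,\qquad YE^c\subset E^s,\qquad YE^s=0 .
\]
By Oseledets' theorem $\Tt_nY\Tt_n^{-1}\to0$. Therefore, almost everywhere,
\begin{equation}\label{eq-V}
\dist\big(\Tt_n(x,t)\VV,\;E^u(f^nx,t)\oplus\Tt_n(x,t)\hat\VV(x,t)\big)\to0 .
\end{equation}
Let $\chi$ be the indicator of the set of $(x,t)$ where $\hat\VV$ is $\eps$-close to $\WW_0$. If $\VV\supset\WW_0$, then $\hat\VV=\WW_0$. Hence these sets cover almost everything as $\VV$ runs through a countable dense family.

Let $\varrho_n(x,z)$ be the contraction with graph $\Tt_n(f^{-n}x,z)\VV$, for $\im z\geq0$. It converges to $\varrho_-(x,z)$ when $\im z>0$. Thus $\varrho_n(x,\cdot)\to\varrho_-(x,\cdot)$ weak$^*$ in $L^\infty(\RR)$. For a bounded measurable set $I$ of parameters, with the Hilbert-Schmidt inner product, it follows that
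\[
\int_I\!\int\chi(f^{-n}x,t)\,\big(\tilde\varrho-\varrho_-,\,\varrho_n-\varrho_-\big)\,d\mu\,dt\to0 .
\]
To see this, approximate $\chi$ in $L^1$ by finite sums of bounded products $\chi_1(x)\chi_2(t)$ and use dominated convergence in $x$.

By \eqref{eq-V} and invariance, $\chi(f^{-n}x,t)\|\varrho_n-\tilde\varrho\|\leq\omega_\eps$ up to an error tending to $0$ in $L^1$. Consequently
\[
\limsup_{n\to\infty}\int_I\!\int\chi(f^{-n}x,t)\big(\|\tilde\varrho-\varrho_-\|^2-C\omega_\eps\big)\,d\mu\,dt\leq0 .
\]
Taking Ces\`aro means replaces $\chi(f^{-n}x,t)$ by $\int\chi(\cdot,t)\,d\mu$, by ergodicity. As $I$ and $\VV$ are arbitrary, $\int\|\tilde\varrho-\varrho_-\|^2d\mu\leq C\int\omega_\eps\,d\mu$ for almost every $t$. Now let $\eps\to0$.

\emph{Step 3.} The finite limit $P_+(x,t)$ is the projection onto $\WW_+$ along $\WW_-$. Hence $\WW_+\cap E^u=0$, and counting dimensions gives $\WW_+=E^s\oplus(\WW_+\cap E^c)$. So $P_+$ is the Oseledets projection onto $E^s$ plus the orthogonal projection onto $\WW_+\cap E^c$. It follows that $P_+-P_+^\dagger$ is the difference of the Oseledets projections onto $E^s$ and $E^u$.
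\end{proof}

\section{Analytic continuation of the invariant subspaces}

If all exponents vanish on an interval, then $P_+$ continues holomorphically across it. With positive exponents this fails in general, because the hyperbolic directions can create a dense set of singularities. We will subtract a finite-time approximation of the hyperbolic part, clear its denominator, and continue what is left up to an exponentially small error.

Fix $0<r\leq1$ and put
\[
\DD_\rho=\{|z|<\rho\},\qquad \DD^\pm=\{|z\mp ir/8|\leq r/16\}.
\]
Constants $C$ in this section may depend on $r$ and on the family $\Tt$. They do not depend on $b$, $x$, $n$ or $\eps$.

\begin{lemma}\label{lem-scalar}
Let $m$ be holomorphic in the upper half-plane with $\im m\geq0$ and $|m(i)|\leq C$. Let $\Delta,p$ be holomorphic in $\DD_r$, real on the real axis and bounded by $1$. Suppose that, for some $y>0$,
\[
\int_{-r}^r\min\{1,|\Delta\re m-p|\}\,dt\leq y^2 .
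\]
Then there is a holomorphic $h$ on $\DD_{r/4}$, purely imaginary on the real axis, with $|h|\leq C$ and
\[
|h-\Delta^2(\Delta m-p)|\leq Cy\quad\text{on }\DD^+ .
\]
\end{lemma}

\begin{proof}
We may assume $y<r/8$, since otherwise $h=0$ works. Put $g=\Delta^2(\Delta m-p)$ and recall that $|m(z)|\leq C/\im z$ in the upper half of $\DD_r$. We claim that, for $|t|\leq r/2$ and $y\leq s\leq5r/8$,
\begin{equation}\label{eq-g}
|g(t+is)|\leq C,\qquad|\re g(t+iy)|\leq Cy .
\end{equation}
Let $\theta=|\Delta(t)|$. By Cauchy's estimate there is $a=a(r)\leq r/8$ such that $\theta/2\leq|\Delta|\leq2\theta$ within distance $2a\theta$ of $t$. If $s\geq a\theta$, then $|\Delta(t+is)|\leq Cs$, so $|g(t+is)|\leq Cs^2$. It remains to treat $y\leq s<a\theta$.

On the upper half-disc of radius $2a\theta$ about $t$ let
\[
\Psi=m-p/\Delta+3i/\theta,\qquad\xi=\arg\Psi-\pi/2 .
\]
There $\im\Psi\geq1/\theta$, so $\xi$ is harmonic and $|\xi|\leq\pi/2$. On the diameter, $|\xi|\leq2\min\{1,|\Delta\re m-p|\}$. The Poisson formula gives
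\[
|\xi|\leq C(y^2/s+s/\theta)\leq Cs/\theta
\]
on the disc of radius $s/2$ about $t+is$. Hence $|(\ln\Psi)'(t+is)|\leq C/\theta$. Integrating down from height $a\theta$, where $|\Psi|\leq C/\theta$, yields $|\Psi(t+is)|\leq C/\theta$. In particular
\[
|\re\Psi(t+iy)|\leq|\Psi|\,|\xi|\leq Cy/\theta^2 .
\]
Now $g=\Delta^3(\Psi-3i/\theta)$, with $|\Delta^3|\leq8\theta^3$ and $|\im\Delta^3(t+iy)|\leq C\theta^2y$. This proves \eqref{eq-g}.

On the upper half of $\DD_{r/2}$ define
\[
h(z)=g(z+iy)-\frac1{\pi i}\int_{-r/2}^{r/2}\frac{\re g(t+iy)}{t-z}\,dt .
\]
Its real part is bounded by $C$ and vanishes on the diameter, so $h$ extends by reflection. On $\DD^+$ we have $|h-g|\leq Cy$. The Borel-Carath\'eodory inequality then bounds $h$ on $\DD_{r/4}$.
\end{proof}

\begin{defini}\label{def-split}
An \emph{$\eps$-splitting} of rank $k$ and length $n$ at $x$ consists of a holomorphic function $\Delta\not\equiv0$, real on the real axis, and a meromorphic family $\pi_s(z)$ of projections of rank $k$, both defined near $\overline{\DD}_r$. With $\pi_u(z)=\pi_s(\bar z)^\dagger$, we require $\pi_s\pi_u=\pi_u\pi_s=0$ and, on $\overline\DD_r$,
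\[
|\Delta|\leq1,\quad\|\Delta\pi_s\|\leq1,\quad\|\Delta\,\Tt_n(x,z)\pi_s\|<\eps,\quad\|\Delta\,\Tt_{-n}(x,z)\pi_u\|<\eps .
\]
\end{defini}

Let $\lambda(z)=1+\max\{\|G_{jl}(z)\|:j,l\in\{0,\pm n\}\}$. We have
\[
P_-\pi_s=-G_{0,n}\Tt_n\pi_s,\qquad P_+\pi_u=G_{0,-n}\Tt_{-n}\pi_u .
\]
Use these identities also at $\bar z$ and take adjoints by \eqref{eq-P-sym}. This gives
\begin{equation}\label{eq-four}
\|P_-\pi_s\|,\ \|\pi_sP_-\|,\ \|P_+\pi_u\|,\ \|\pi_uP_+\|\ \leq\ \lambda\eps/|\Delta| ,
\end{equation}
both for non-real $z$ and for the boundary values. On $\DD^\pm$ one has $\lambda\leq C$.

\begin{prop}\label{prop-cont}
Assume $k(t)\leq k$ for $|t|<r$, and let an $\eps$-splitting of rank $k$ at $x\in\supp\mu$ be given, with $\eps<1$. Then there is a holomorphic matrix function $H$ on $\DD_{r/4}$ with $\|H\|\leq C$ and
\begin{align*}
\|H-\Delta^9(P_+-\pi_s)\|&\leq C\eps^{1/8}\quad\text{on }\DD^+,\\
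\|H-\Delta^9(P_--\pi_u)\|&\leq C\eps^{1/8}\quad\text{on }\DD^- .
\end{align*}
\end{prop}

\begin{proof}
The conditions of Definition~\ref{def-split} are open in $x$, and the conclusion is closed in $x$ by Montel's theorem. By Theorem~\ref{th-kot} we may therefore assume that $Z=P_+-P_+^\dagger$ has rank at most $2k$ for almost every $|t|<r$.

For such $t$ put
\[
R=\pi_s-\pi_u,\qquad\Pi=\pi_s+\pi_u,\qquad\Pi'=\one-\Pi,\qquad Y=Z-R .
\]
Then $\Pi=R^2$ is a projection of rank $2k$, and $\|R\|,\|\Pi\|\leq2/|\Delta|$. By \eqref{eq-four} and its adjoint, $\|Y\Pi\|,\|\Pi Y\|\leq4\lambda\eps/|\Delta|$. We claim that
\begin{equation}\label{eq-Y}
|\Delta|^3\|Y\|\leq C\lambda^2\eps .
\end{equation}
If $|\Delta|^2<16\lambda\eps$, this follows from $\|Y\|\leq4\lambda/|\Delta|$. Otherwise $\|RY\Pi\|\leq1/2$. Then $\Pi Z\Pi=R(\Pi+RY\Pi)$ is invertible on the range of $\Pi$, with inverse bounded by $4/|\Delta|$. Since $\rank Z\leq2k$, the Schur complement of this block vanishes:
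\[
\Pi'Y\Pi'=\Pi'\,Y\Pi\,(\Pi Z\Pi)^{-1}\,\Pi Y\,\Pi' .
\]
The right side has norm at most $C\lambda^2\eps^2/|\Delta|^5\leq C\lambda\eps/|\Delta|^3$. As $Y=Y\Pi+\Pi Y\Pi'+\Pi'Y\Pi'$, we obtain \eqref{eq-Y}. By Lemma~\ref{lem-green},
\[
\int_{-r}^r\min\{1,|\Delta|^3\|Y\|\}\,dt\leq C\eps^{1/4}\int_{-r}^r\lambda^{1/2}dt\leq C\eps^{1/4}.
\]

The Herglotz matrix $M=i\Gg(P_+-\frac12)$ has hermitian part $\frac i2\Gg Z$ on the real axis, and $\frac i2\Gg R$ is hermitian there. For a unit vector $v$ apply Lemma~\ref{lem-scalar}, with $\Delta^3$ in place of $\Delta$, to
\[
m=v^*Mv,\qquad p=\tfrac i2\Delta^3v^*\Gg Rv,\qquad y=C\eps^{1/8}.
\]
Do this for finitely many $v$ such that the $vv^*$ form a real basis of the hermitian matrices. We get a holomorphic $H_0$ on $\DD_{r/4}$ with $\|H_0\|\leq C$ and $H_0(\bar z)=H_0(z)^\dagger$, which is $C\eps^{1/8}$-close to $\Delta^9(P_+-\frac12-\frac12R)$ on $\DD^+$. The function $H=H_0+\frac12\Delta^9\Pi'$ satisfies the first estimate. The second is its adjoint.
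\end{proof}

This leads to the determinism statement. It is an analogue of Remling's oracle theorem \cite{Re}, whose matrix version \cite{CF} concerns absolutely continuous spectrum of full multiplicity.

\begin{prop}\label{prop-det}
There are an absolute constant $\tau\in(0,1)$ and $\beta=\beta(r,\Tt)>0$ with the following property. Let $b$ and $b'$ both satisfy $k(t)\leq k$ for $|t|<r$. Let $x\in\supp\mu$, and assume $b(f^jx)=b'(f^jx)$ for $-l\leq j<n$, where $l\geq n$. If $b$ has an $\eps$-splitting of rank $k$ and length $n$ at $x$, with $\eps<1$, then
\[
\|\Delta^{18}P_-(x,z)P'_+(x,z)\|\leq C\big(\eps^{1/8}+e^{-\beta l}\big)^\tau\quad\text{on }\DD^+ .
\]
Here primes denote objects belonging to $b'$.
\end{prop}

\begin{proof}
The same splitting serves for $b'$. Take $H,H'$ from Proposition~\ref{prop-cont} and put $\Phi=(\Delta^9-H)H'$. It is holomorphic and bounded by $C$ on $\DD_{r/4}$. We have
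\begin{align*}
(P_-+\pi_s)(P'_+-\pi_s)&=P_-P'_+-P_-\pi_s-\pi_sP'_- ,\\
(P_++\pi_u)(P'_--\pi_u)&=P_+P'_--P_+\pi_u-\pi_uP'_+ .
\end{align*}
By \eqref{eq-four}, up to errors $C\eps^{1/8}$, the function $\Phi$ equals $\Delta^{18}P_-P'_+$ on $\DD^+$ and $\Delta^{18}P_+P'_-$ on $\DD^-$.

The two cocycles agree on the last $l$ sites, so $P_+P'_-=-G_{0,-l}\,G'_{-l,0}$. By uniform hyperbolicity this is at most $Ce^{-\beta l}$ on $\DD^-$. The two-constants theorem in $\DD_{r/4}\setminus\DD^-$ carries the resulting bound for $\Phi$ over to $\DD^+$. Its exponent $\tau$ does not depend on $r$, by scaling.
\end{proof}

The next lemma goes in the opposite direction. It shows that a perturbation starting at time $n$ is visible at time $0$, as long as the $d$-th singular value of the intervening product is not large.

\begin{lemma}\label{lem-sens}
Let $\delta$ be small enough. Let $\varphi\in C(\XX,[-1,1])$ vanish at $f^jx$ for $0\leq j<n$, and let $a=|\varphi(f^nx)|>0$. Denote by $P_+^{\alpha,s}$ the stable projection at $x$ for $b+s\varphi\,\ee_\alpha$, and put $\sigma(z)=\sigma_d(\Tt_n(x,z)^{-1})$. Then there is a holomorphic $\Theta$ near $\DD^+$ such that
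\begin{equation}\label{eq-Theta1}
\frac1{|\DD^+|}\int_{\DD^+}\ln|\Theta|\geq C\ln a-C
\end{equation}
and, on $\DD^+$, for $0<s<1/C$,
\begin{equation}\label{eq-Theta2}
s\,|\Theta(z)|\leq C\sigma(z)\sigma(\bar z)\Big(\max_{\alpha\geq1}\|P_-P_+^{\alpha,s}\|+s^2\Big).
\end{equation}
The constants do not depend on $\varphi$.
\end{lemma}

\begin{proof}
In case (A) let $\varrho=\varrho_+$. With $\zeta=e^{2iz}$ and the M\"obius action on graphs,
\begin{equation}\label{eq-rec-A}
\varrho(x)=\Big(\Aa(x)^{-1}e^{-\sum b_\alpha(x)Q_\alpha}\Big)\cdot\Big(\zeta\,e^{2ib_0(x)}\varrho(fx)\Big).
\end{equation}
For $\zeta$ in a compact subset of the unit disc, these maps send the closed unit ball of $\MM$ strictly inside itself. This persists when $b$ is replaced by $b+s\varphi\ee_\alpha$ with small complex $s$. So $\varrho$ lies in $\MM$, is bounded by $1$, and is holomorphic in $(\zeta,s)$.

In case (B) write $\WW_+=\Cc\{(\varrho v,v):v\in\CC^d\}$. Then $\varrho(x)$ is the first diagonal block of $(E+z-H_x^+)^{-1}$, where $H^+_x$ is the half-line operator with potential $V-\diag b$. It is symmetric, and
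\begin{equation}\label{eq-rec-B}
\varrho(x)=\big(E+z-V(x)+\diag b(x)-\varrho(fx)\big)^{-1}.
\end{equation}
For $z\in\DD^+$ it is again bounded and holomorphic in small complex $s$.

Let $\dot\varrho_\alpha$ be the derivative at $s=0$. In both cases Cauchy's estimate gives, on $\DD^+$,
\[
s\|\dot\varrho_\alpha(x)\|\leq\|\varrho^{\alpha,s}(x)-\varrho(x)\|+Cs^2\leq C\|P_-P_+^{\alpha,s}\|+Cs^2 .
\]
So \eqref{eq-Theta2} will follow from
\begin{equation}\label{eq-Theta3}
|\Theta(z)|\leq C\sigma(z)\sigma(\bar z)\max_\alpha\|\dot\varrho_\alpha(x)\| .
\end{equation}
Put $B_\alpha=\dot\varrho_\alpha(f^nx)$. Since $\Tt_n(x,z)$ does not depend on $s$, we have $\dot\varrho_\alpha(x)=XB_\alpha Y$. Here $Y$ represents the restriction of $\Tt_n$ to $\WW_+$, and $X$ represents the map induced by $\Tt_n^{-1}$ on the quotients by $\WW_+$. These spaces have dimensions $c\geq d$ and $d$. The min-max principle and \eqref{eq-sym} give
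\begin{equation}\label{eq-XY}
\|Y\|\geq\frac1{C\sigma(z)},\qquad\|X\|\geq\frac1{C\sigma_d(\Tt_n(x,z))}=\frac1{C\sigma(\bar z)} .
\end{equation}

\emph{Case (A).} Let $\Theta$ be the determinant of $(B_\alpha)_\alpha$ in the basis $(E_\alpha)_\alpha$. For unit vectors $u_1,u_2$ there is $B\in\MM$ with $\|B\|\leq2$ and $|u_1^*Bu_2|\geq1$. One takes $B=u_1u_2^*$, and adds its transpose in the symmetric case. Choosing singular vectors of $X$ and $Y$, we get $\|XBY\|\geq\|X\|\,\|Y\|$. By Cramer's rule, $\Theta B$ is a combination of the $B_\alpha$ with bounded coefficients. With \eqref{eq-XY} this proves \eqref{eq-Theta3}.

As a function of $\zeta$, the determinant $\Theta$ is holomorphic in the unit disc, with uniform bounds on compact subsets. By \eqref{eq-rec-A}, at $\zeta=0$,
\[
B_\alpha=\varphi(f^nx)\,\partial_{w_\alpha}\Big[\big(\Aa(f^nx)^{-1}e^{-\sum w_\alpha Q_\alpha}\big)\cdot\nul\Big]_{w=b(f^nx)} .
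\]
At $w=0$, the derivatives of $e^{-\sum w_\alpha Q_\alpha}\cdot\nul$ are the matrices $-E_\alpha$. The matrices $\Aa^{-1}$ act as a compact family of automorphisms of the ball. So for small $\delta$ we have $|\Theta|\geq a^{\dim\MM}/C$ at $\zeta=0$. Apply the sub-mean inequality to $\ln|\Theta|$ on a centered disc containing the image of $\DD^+$. Together with the upper bound, it gives \eqref{eq-Theta1}.

\emph{Case (B).} By \eqref{eq-rec-B} we can take $Y=\varrho(f^{n-1}x)\cdots\varrho(x)$ and $X=Y^\top$. Let $\Theta$ be the resultant of the $d$ quadratic forms $u\mapsto z^2u^\top B_\alpha u$ on $\CC^d$. The resultant is a homogeneous polynomial in the coefficients. It vanishes if the forms have a common nontrivial zero, and it equals $1$ for $u_1^2,\dots,u_d^2$.

For a unit vector $u$, the forms with matrices $B_\alpha-(u^\top B_\alpha u)\bar u\bar u^\top$ all vanish at $u$. Hence $|\Theta|\leq C\max_\alpha|u^\top B_\alpha u|$ on $\DD^+$. For a top left singular vector $u$ of $Y$ one has $|u^\top B_\alpha u|\leq\|Y^\top B_\alpha Y\|/\|Y\|^2$. This proves \eqref{eq-Theta3}.

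Finally, $\Theta$ is holomorphic on the Riemann sphere minus a fixed real interval, with uniform bounds on compact subsets. At $z=\infty$ the forms are $-\varphi(f^nx)u_\alpha^2$, so $|\Theta(\infty)|$ is a fixed power of $a$. After mapping this domain to a disc, \eqref{eq-Theta1} follows as before.
\end{proof}

\section{Perturbations vanishing along an orbit}

In this section the main theorems are proved. Write $x_j=f^jx$. Let $\Bb$ be a real topological vector space of continuous functions on $\XX$ that contains the constants, and whose topology is at least as fine as the uniform one. For $b\in\Bb^N$ let $L_j(b)$ denote the exponents of $x\mapsto\Tt(x,b(x))$.

\begin{defini}\label{def-flex}
The space $\Bb$ is \emph{flexible} if, for every neighborhood $\Vv$ of $0$ and every $\theta>0$, the points $x$ with the following property do not form a $\mu$-null set. For infinitely many $\ell$ there is $\varphi\in\Vv$ with
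\begin{equation}\label{eq-flex}
\varphi(x_0)=\dots=\varphi(x_{\ell-1})=0,\qquad|\varphi(x_\ell)|\geq e^{-\theta\ell}.
\end{equation}
\end{defini}

\begin{theorem}\label{th-crit}
Let $\Tt$ be a family of type {\rm(A)} or {\rm(B)}. If $\Bb$ is flexible, then the $b$ with $L_d(b)>0$ are dense in $\{b\in\Bb^N:\sup|b|<\delta\}$.
\end{theorem}

\begin{proof}
Suppose that $L_d=0$ on a nonempty open subset $\Uu$. Choose $b\in\Uu$ for which the number $k<d$ of positive exponents is maximal. Below, $L^j$ means $L^j(b)$. Put $\gamma=L_k(b)$ if $k\geq1$ and $\gamma=1$ if $k=0$, and let
\[
\eta=10^{-6}\,\tau\gamma .
\]
Choose $n_0$, and then $r\leq1$, such that for all $j$
\[
\frac1{n_0}\int\sup_{|z|\leq r}\ln\|\Lambda^j\Tt_{n_0}(x,z)\|\,d\mu<L^j+\eta/2 .
\]
After decreasing $r$, we find a balanced neighborhood $\Vv$ of $0$, consisting of functions bounded by $1$, such that $b+t\ee+\varphi\ee_\alpha\in\Uu$ for $|t|\leq r$ and $\varphi\in\Vv$. By maximality, all these cocycles have at most $k$ positive exponents.

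Let $\beta$ be as in Proposition~\ref{prop-det}. Given $x$ and a large $\ell$, put
\[
n=\lfloor\ell\min\{1/4,\beta/\gamma\}\rfloor,\qquad x'=x_{\ell-n}.
\]
For almost every $x$, subadditivity and Birkhoff's theorem give, for all large $\ell$,
\begin{equation}\label{eq-up}
\|\Lambda^j\Tt_n(x',z)^{-1}\|,\ \|\Lambda^j\Tt_n(x_{\ell-2n},z)\|\ \leq\ e^{n(L^j+\eta)},\qquad|z|\leq r .
\end{equation}
Here we used \eqref{eq-sym} for the inverse, and the fact that $n$ is proportional to $\ell$.

\emph{Construction of a splitting at $x'$.} Let the columns of $S_0$ and $U_0$ be orthonormal bases of $E^s(x_\ell)$ and $E^u(x_{\ell-2n})$, taken at $z=0$. Define
\begin{gather*}
S(z)=\Tt_n(x',z)^{-1}S_0,\qquad U(z)=\Tt_n(x_{\ell-2n},z)U_0,\qquad\Gamma(z)=U(\bar z)^*\Gg S(z),\\
\pi_s(z)=S(z)\Gamma(z)^{-1}U(\bar z)^*\Gg,\qquad
\Delta(z)=e^{-4n(L^k+\eta)}\det\Gamma(z)\,\overline{\det\Gamma(\bar z)} .
\end{gather*}
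For $k=0$ this means $\pi_s=0$ and $\det\Gamma=1$. Since $E^s$ and $E^u$ are isotropic, \eqref{eq-sym} gives $\pi_s\pi_u=\pi_u\pi_s=0$.

The Jacobians of $\Tt_j(x,0)$ on $E^u$ and $E^s$ are $e^{\pm jL^k+o(j)}$. By invariance of the form, the pairing of $E^u(x_j)$ with $E^s(x_j)$ has determinant of modulus $e^{o(j)}$ in orthonormal bases. Thus $|\det\Gamma(0)|=e^{2nL^k+o(\ell)}$, and for large $\ell$
\begin{equation}\label{eq-D0}
\Delta(0)\geq e^{-5\eta n}.
\end{equation}

Passing to orthonormal bases of the ranges of $S(z)$ and $U(\bar z)$ shows that
\[
|\det\Gamma(z)|\,\max\{1,\|\pi_s(z)\|\}\leq\|\Lambda^kS(z)\|\,\|\Lambda^kU(\bar z)\| .
\]
For $k\geq1$, the norm of $\Tt_n(x',z)$ on the range of $S(z)$ equals $\|\Lambda^{k-1}S(z)\|/\|\Lambda^kS(z)\|$. The same holds for $\Tt_{-n}(x',z)$ and $U(z)$. With \eqref{eq-up} and $L^{k-1}=L^k-\gamma$ we obtain
\[
|\Delta|\leq1,\qquad\|\Delta\pi_s\|\leq1,\qquad\|\Delta\Tt_n\pi_s\|,\ \|\Delta\Tt_{-n}\pi_u\|\leq e^{-\gamma n}.
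\]
So we have an $\eps$-splitting at $x'$ with $\eps=2e^{-\gamma n}$, and trivially so if $k=0$. Since $k<d$ and $L^{k+1}=L^k$, we also have
\begin{equation}\label{eq-sig}
\sigma_d\big(\Tt_n(x',z)^{-1}\big)\leq\frac{\|\Lambda^{k+1}\Tt_n^{-1}\|}{\|\Lambda^k\Tt_n^{-1}\|}
\leq\frac{e^{n(L^k+\eta)}}{\|\Lambda^kS(z)\|}\leq\frac1{|\Delta(z)|}.
\end{equation}

\emph{The contradiction.} Let $\theta>0$. By flexibility there is an $x\in\supp\mu$ for which all of the above holds, and there are arbitrarily large $\ell$ with $\varphi\in\Vv$ satisfying \eqref{eq-flex}. Put $s=e^{-\tau\gamma n/16}$. Apply Proposition~\ref{prop-det} at $x'$ to $b$ and $b+s\varphi\ee_\alpha$, with $l=\ell-n$. As $\beta l\geq\gamma n/8$, it gives
\[
\|\Delta^{18}P_-P_+^{\alpha,s}\|\leq Cs^2\quad\text{on }\DD^+ .
\]
Lemma~\ref{lem-sens} at $x'$ and \eqref{eq-sig} now yield $|\Delta|^{20}|\Theta|\leq Cs$ on $\DD^+$.

The function $\ln|\Delta|$ is subharmonic and nonpositive, and $|\DD_r|=256|\DD^+|$. By \eqref{eq-D0}, its mean over $\DD^+$ is at least $-1280\,\eta n$. Averaging logarithms and using \eqref{eq-Theta1}, we get
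\[
\frac{\tau\gamma}{16}\,n\leq25600\,\eta n+C\theta\ell+C\leq\frac{\tau\gamma}{32}\,n+C\theta\ell+C .
\]
Neither $C$ nor the positive limit of $n/\ell$ depends on $\theta$. For small $\theta$ and large $\ell$ this is impossible.
\end{proof}

It remains to find analytic functions as in \eqref{eq-flex}. We use the times at which an orbit comes closer to a given point than ever before.

\begin{lemma}\label{lem-rec}
Let $\chi:\XX\to[0,1]$ be continuous, vanish somewhere on $\supp\mu$, and satisfy $\ln\chi\in L^1(\mu)$. For almost every $x$ there is a sequence of times $\ell\to\infty$ along which $\chi(x_\ell)\to0$ and
\[
\sum_{j<\ell}\big|\ln|\chi(x_j)-\chi(x_\ell)|-\ln\chi(x_j)\big|=o(\ell).
\]
\end{lemma}

\begin{proof}
Put $\psi_u=\big|\ln|1-u/\chi|\big|$. Its mean over $u\in(0,a)$ is at most $C\ln(1+a/\chi)$, which tends to $0$ in $L^1(\mu)$ as $a\to0$. Choose $u_i\downarrow0$ with $\int\psi_{u_i}d\mu\leq4^{-i}$. By the maximal ergodic theorem and the Borel-Cantelli lemma, for almost every $x$ and all large $i$, every Birkhoff average of $\psi_{u_i}$ at $x$ is at most $2^{-i}$.

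Let $\ell$ be the first time with $\chi(x_\ell)<u_i$. It is finite by ergodicity. It tends to infinity with $i$, because $\chi>0$ almost everywhere. The $j$-th term of the sum is at most $\psi_{u_i}(x_j)$.
\end{proof}

\begin{prop}\label{prop-flex}
\begin{enumerate}[{\rm (i)}]
\item If \eqref{eq-LP} holds, then $C^\omega(\XX)$ is flexible.
\item If $\dim\XX\geq2$ and $\supp\mu$ has positive volume, then $C^\omega_h(\XX)$ is flexible.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\chi$ be the squared Euclidean distance to the point $y$ of \eqref{eq-LP}, scaled to be at most $1$. Given $\theta>0$, choose $\rho>0$ with $\int\ln^+(\rho/\chi)\,d\mu<\theta$. For $a\in[0,1]$ let
\[
g_a=\frac{a-\chi}{\max\{a,\rho\}}\;e^{-\chi/\rho}.
\]
Since $|a-\chi|\leq\max\{a,\chi\}\leq\max\{a,\rho\}\,e^{\chi/\rho}$, we have $|g_a|\leq1$ on $\XX$. The $g_a$ are equicontinuous on a complex neighborhood of $\XX$. So there is $h>0$ with $\|g_a\|_h\leq e^\theta$ for all $a$. The function
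\[
\varphi=e^{-2\theta\ell}\prod_{j<\ell}g_{\chi(x_j)}
\]
vanishes at $x_0,\dots,x_{\ell-1}$. It satisfies $\|\varphi\|_h\leq e^{-\theta\ell}$, so it lies in $\Vv$ for large $\ell$. Along the times of Lemma~\ref{lem-rec}, Birkhoff's theorem gives
\[
\frac1\ell\ln|\varphi(x_\ell)|\to-2\theta-\int\ln^+(\rho/\chi)\,d\mu>-3\theta .
\]
As $\theta$ is arbitrary, this proves (i).

(ii) Here the orbit is covered by algebraic curves of small total degree. There are two ambient coordinates $\xi=(\xi_1,\xi_2)$ such that $\xi(\supp\mu)$ has positive area. Scale them so that $|\xi|\leq1/2$. Let $K$ be a large integer; constants below do not depend on $K$.

Choose, measurably in $x$, a real polynomial $p_x$ of degree at most $K$ in each of two variables that vanishes at $\xi(x_j)$ for $0\leq j<K^2$. Normalize it so that its largest coefficient has modulus $1$. Then $\|p_x\circ\xi\|_h\leq e^{CK}$. The maximum of $|p_x|$ on $[-1,1]^2$ lies between $e^{-CK}$ and $e^{CK}$, so the Remez inequality gives
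\[
\int_{[-1,1]^2}\big|\ln|p_x(y)|\big|\,dy\leq CK .
\]
By Fubini's theorem there is $y\in\xi(\supp\mu)$ such that $\int|\ln|p_x(y)||\,d\mu(x)\leq CK$ and such that $\chi=|\xi-y|^2$ has an integrable logarithm.

Call $x$ \emph{good} if $|p_x|\geq|p_x(y)|/2$ on the disc of radius $\rho$ about $y$, and \emph{bad} otherwise. The measure of the bad set tends to $0$ with $\rho$. So for small $\rho$ the function
\[
F(x)=K+\big|\ln|p_x(y)|\big|+1_{\rm bad}(x)\sum_{j<K^2}\big(1+|\ln\chi(x_j)|\big)
\]
has integral at most $CK$. Apply Birkhoff's theorem to $f^{K^2}$. On a set of positive measure,
\[
\sum_{0\leq i<\ell/K^2}F(x_{iK^2})\leq C\ell/K\quad\text{for all large }\ell .
\]
Take such an $x$, and take $\ell$ from Lemma~\ref{lem-rec}. Cut $\{0,\dots,\ell-1\}$ into blocks of length $K^2$ and a shorter remainder. Let $\varphi_0$ be the product of the following factors: $p_{x_{iK^2}}\circ\xi$ for each full block whose initial point $x_{iK^2}$ is good, and $\chi(x_j)-\chi$ for each index $j$ outside these blocks.

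Then $\varphi_0$ vanishes at $x_0,\dots,x_{\ell-1}$. For large $\ell$ we have $|\xi(x_\ell)-y|<\rho$. The remainder contributes $o(\ell)$ to the logarithms, because $\ln\chi(x_j)=o(j)$. Hence
\[
\ln\|\varphi_0\|_h\leq C\ell/K,\qquad\ln|\varphi_0(x_\ell)|\geq-C\ell/K .
\]
So $\varphi=e^{-2C\ell/K}\varphi_0$ lies in $\Vv$ for large $\ell$, and it satisfies \eqref{eq-flex} once $3C/K\leq\theta$.
\end{proof}

The space $C^\infty(\XX)$ need not be flexible if the support of $\mu$ is extremely thin. In that case the hyperbolic directions turn out to be dominated, and Avila's local version of the Herman-Avila-Bochi formula applies to the center.

\begin{prop}\label{prop-sm}
Let $f$ be Lipschitz, $\mu$ non-atomic, and $\Aa$ or $V$ H\"older. Then the conclusion of Theorem~\ref{th-crit} holds for $\Bb=C^\infty(\XX)$.
\end{prop}

\begin{proof}
Suppose not, and choose $\Uu$, $b$ and $k<d$ as in the proof of Theorem~\ref{th-crit}. By that theorem, $\Bb$ is not flexible.

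\emph{Domination.} A bump function of radius $e^{-\theta\ell}$ and height $e^{-(j+1)\theta\ell}$ is $C^j$-small for large $\ell$. Failure of flexibility therefore gives $\theta>0$ such that, for almost every $x$,
\[
\dist(x_\ell,\{x_0,\dots,x_{\ell-1}\})<e^{-\theta\ell}\quad\text{for all large }\ell .
\]
Iterate this inequality, and use that the forward orbit is dense in $\supp\mu$. It follows that each $y\in\supp\mu$ lies within $Ce^{-\theta\ell}$ of some $x_j$ with $j<\ell$.

Take $\ell=Kn$ with a large constant $K$. Since $f$ is Lipschitz and the cocycle is H\"older,
\[
\|\Tt_n(y,0)\Tt_n(x_j,0)^{-1}-\one\|\leq e^{-n}\quad\text{for large }n .
\]
By the Oseledets-Pesin reduction, $\ln\sigma_i(\Tt_n(x_j,0))=nL_i(b)+o(\ell)$ uniformly in $j<\ell$. So $\frac1n\ln\sigma_i(\Tt_n(y,0))\to L_i(b)$ uniformly on $\supp\mu$.

For $k\geq1$ this is a uniform exponential gap between $\sigma_k$ and $\sigma_{k+1}$, which implies a dominated splitting of index $k$ over $\supp\mu$ \cite{BG}. Domination persists under uniformly small complex perturbations, and $L^k$ is pluriharmonic where it holds \cite{Ru,AJS}. Thus $L^k$ is pluriharmonic on a uniform complex neighborhood of $b$. For $k=0$ this is trivial.

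\emph{Passage to the uniform topology.} The following argument is that of \cite[Section~2]{Av}, applied to $L^d-L^k$. Fix small $r,\delta'>0$ with $b+t\ee\in\Uu$ for $|t|\leq r$. Let $b_1\in\Bb^N$ satisfy $\sup|b_1|\leq\delta'$. For $|z|\leq r$ and complex $|s|<2$ put
\[
u(z,s)=(L^d-L^k)\big(b+z\ee+s(r^2-z^2)b_1\big).
\]
For $\im z>0$ we have $|\im(s(r^2-z^2))|\leq5r\im z$ in each of three cases: $s$ is real, or $|z|=r$, or $z=ir/2$. For small $\delta'$ the second inequality of \eqref{eq-mon} then persists with $\kappa/2$. So in these cases the cocycle is uniformly hyperbolic with $d$-dimensional unstable space, and $L^d$ is pluriharmonic near it.

For real $s$, the function $u(\cdot,s)$ is bounded and subharmonic in $\DD_r$, and harmonic in the upper half. Its nontangential limits equal $u(t,s)\geq0$ almost everywhere, since the means of $|u(\cdot,s)-u(t,s)|$ over small discs about $t$ tend to $0$. Let $\omega$ be the harmonic measure of the half-disc at $ir/2$. Then
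\[
\int_{-r}^ru(t,s)\,d\omega(t)=u(ir/2,s)-\int_{|z|=r}u(z,s)\,d\omega(z).
\]
The right side is harmonic in $|s|<2$. The left side vanishes for small real $s$, because the cocycles involved lie in $\Uu$. So it vanishes for all real $|s|<2$.

Hence $(L^d-L^k)(b+t\ee+sb_1)=0$ for almost all real $|t|<r/2$, $|s|<r^2$. A subharmonic function that vanishes almost everywhere on an open interval vanishes on the whole interval. Applying this in $t$ and then in $s$ gives $L_d(b+sb_1)=0$ for all $|s|<r^2$.

We have shown that $L_d=0$ on a neighborhood of $b$ in $\Bb^N$ for the \emph{uniform} topology. But with that topology $\Bb$ is flexible, since almost every orbit is non-periodic. This contradicts Theorem~\ref{th-crit}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th-an}, \ref{th-sm} and \ref{th-sp}]
In the symplectic cases, conjugate by $\Cc$. Given $\Aa$, form the family of type (A). For $p=0$, first approximate $\Aa$ by a smooth cocycle. Let $\Bb$ be $C^\omega(\XX)$, $C^\omega_h(\XX)$ or $C^\infty(\XX)$, as appropriate. The map $b\mapsto\Tt(\cdot,b(\cdot))$ is continuous from $\Bb^N$ to the space of cocycles in question, and it sends $0$ to $\Aa$. By Theorem~\ref{th-crit} with Proposition~\ref{prop-flex}, or by Proposition~\ref{prop-sm}, every neighborhood of $0$ contains some $b$ with $L_d(b)>0$.
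\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-strip}]
Apply the same results to the family of type (B). The matrix $\Cc^*\Tt(x,b(x))\Cc$ is the transfer matrix at the energy $E$ for the potential $V-\diag b$.
\end{proof}

\end{document}
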